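# Revenue Maximization for Dynamic Auctions with Many Buyers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers one item in each of $T$ periods to $n$ buyers, whose values are independent and are revealed to them over time. We study the computation of the revenue-optimal dynamic auction under ex post individual rationality. Approximation schemes were known for a constant number of buyers, while the best polynomial-time guarantee for an arbitrary number was a $1/5$ fraction of the optimal revenue. We give a polynomial-time approximation scheme for arbitrary $n$ and $T$ and arbitrary finitely supported distributions. The mechanism is exactly dynamic Bayesian incentive compatible, and a truthful buyer never has negative utility in any period. One step of our approach loosely resembles the opt-out mechanisms that Gonczarowski, Immorlica, Li and Lucier introduced for buyers with participation costs.

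## 1 Introduction

A seller with one item and independent buyers maximizes revenue by running the auction of Myerson (1981). Many sellers, such as advertising platforms, meet the same buyers repeatedly. Repeating Myerson's auction is then suboptimal, even if values are independent across periods and no buyer may ever end up with negative utility.

For example, take one buyer and two periods, with a value of $1$ or $2$ in each period with equal probability. Separate sales earn $2$ in total. Suppose instead that the buyer may either pay $1$ for today's item and face a price of $2$ tomorrow, or pay $1.5$ and face a price of $1$ tomorrow. She is indifferent between these options. If she takes the second exactly when today's value is $2$, her utility is never negative and the seller earns $2.25$. In general the gap is unbounded (Papadimitriou et al., 2016).

In the example the seller pays information rents with a promise of future utility. One such promise per buyer is all that an optimal auction needs to remember. This gives approximation schemes by dynamic programming when there are few buyers (Ashlagi et al., 2016; Mirrokni et al., 2016, 2019). With $n$ buyers, however, the state of the dynamic program has $n$ dimensions. It does not split across buyers, since keeping a promise to one buyer takes items away from the others.

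When both $n$ and $T$ are part of the input, the best polynomial-time guarantee we are aware of is the $5$-approximation of Mirrokni et al. (2020). This leaves open whether the optimal revenue can be approximated arbitrarily well in polynomial time. We show that it can.

### 1.1 Our Contributions

**An Approximation Scheme.** Our benchmark $\mathrm{OPT}$ is the highest revenue of any dynamic Bayesian incentive compatible (DBIC) and ex post individually rational mechanism. Let $|I|$ be the length of the input, which lists the value distributions.

**Theorem 1.** *For every $\epsilon>0$, there is a randomized mechanism with expected revenue at least $(1-\epsilon)\mathrm{OPT}$ that can be computed and run in time $|I|^{(1/\epsilon)^{O(1/\epsilon)}}$. It is exactly DBIC, and a truthful buyer has non-negative utility in every period for every realization of the values and the seller's coins.*

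The distributions may differ across buyers and periods. We assume neither regularity nor a bound on the ratio of welfare to revenue.

**Opting Out.** Our mechanism has a loose parallel in the treatment of participation costs by Gonczarowski et al. (2021), who separate truthfulness from participation. They fix a truthful rule, track the utility it provides as an explicit variable, and let the buyer opt out when that utility is insufficient. They then combine buyers through ex-ante allocation caps, with contention resolution that leaves each buyer's incentives intact.

We use such caps and contention resolution in Step 1 below, and a seller-side form of opting out to tolerate errors. The seller follows truthful rules whose promises are only approximately consistent, and tracks what she actually owes. When the two drift apart, part of the buyer's account opts out of the plan and is repaid through posted prices. The construction has three steps.

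*Step 1: Limiting Contention.* We show that reserve prices and ex-ante caps, fixed in advance, cost little revenue. This lets us assign each buyer and period a *stake*, which bounds the loss from opting out. Even with heavy tails, the stakes sum to $O_\epsilon(\mathrm{OPT})$.

*Step 2: Implementing an Inconsistent Plan.* We turn any plan into an exactly truthful mechanism. The loss is a small fraction of the stakes plus a quadratic penalty for the plan's inconsistency.

*Step 3: Computing a Plan.* The penalty of every plan is $O_\epsilon(\mathrm{OPT})$. Hence a number of Frank–Wolfe steps depending only on $\epsilon$ nearly maximizes revenue minus penalty. Each iterate is exponentially large, but can be evaluated at any one history in polynomial time.

### 1.2 Related Work

Papadimitriou et al. (2016) initiated the computational study of ex post individually rational dynamic auctions. For constantly many buyers, they give a linear program of size polynomial in the number of complete value sequences. For independent periods, Ashlagi et al. (2016) and Mirrokni et al. (2016) show that a scalar state per buyer suffices, in the tradition of promised utility (Spear and Srivastava, 1987), and obtain an FPTAS for one buyer. Our Lemmas 2 and 3 are versions of this representation. Mirrokni et al. (2019) give an FPTAS for constantly many buyers under a stronger incentive constraint, discussed in Section 6. The $5$-approximation of Mirrokni et al. (2020) has a virtue that our mechanism lacks: it needs no knowledge of future distributions.

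Several of our tools come from static mechanism design. Ex-ante caps go back to Alaei (2014). Resampling reports while preserving their distribution appears in Hartline and Lucier (2010). Hiding a real report among independent samples appears in Hartline et al. (2011).

Recursive simulation of bounded depth was used for optimal stopping by Chen and Goldberg (2018). Zhang and Jaillet (2025) evaluate first-order iterates recursively to solve multistage convex programs with additive error $O(\epsilon T)$. Step 3 applies the same principle to the method of Frank and Wolfe (1956). Steps 1 and 2 are what yield a multiplicative guarantee and exact constraints.

### 1.3 Roadmap

Section 2 defines the model. Sections 3, 4 and 5 carry out the three steps, and Section 6 discusses variants and open questions. The lemmas are proved in the appendices.

## 2 Model and Preliminaries

At the start of period $t\in\{1,\dots,T\}$, buyer $i$ learns her value $v_{it}\sim F_{it}$ for that period's item. All values are independent. Each $F_{it}$ has finite support $V_{it}\subset\mathbb{Q}_{\ge0}$ and rational probabilities. The buyers simultaneously report values in their supports. The seller then allocates the item to at most one buyer and charges payments, which may be negative. Utilities are quasilinear and additive over periods.

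Past reports are public, and $h_t$ denotes all reports through period $t$. We write $\mathbf{E}_v$ for expectation over one buyer's current value only. Algorithms may toss coins of rational bias.

**Mechanisms.** Let $X_{it}(h_t)$ and $P_{it}(h_t)$ be the allocation probability and expected payment, and let $U_{it}(h_t)$ be buyer $i$'s expected utility after period $t$ under truthful reporting. A mechanism is *DBIC* if, for all $i,t,h_{t-1}$ and $v\in V_{it}$, the report $v'=v$ maximizes
$$\mathbf{E}[\,vX_{it}-P_{it}+U_{it}\mid h_{t-1},\,v_{it}=v'\,].$$
It is *ex post individually rational* if $\sum_t(v_{it}X_{it}-P_{it})\ge0$ for all $i$ and $h_T$. We write $\mathrm{OPT}$ for the largest expected revenue under these two constraints.

**Interim Allocations.** Fix a period. Non-negative functions $x_i$ on $V_{it}$ are *feasible* if the item can be allocated so that buyer $i$ wins with probability $x_i(v)$ given $v_{it}=v$. For sets $A_i\subseteq V_{it}$, let $B(A)$ be the probability that $v_{it}\in A_i$ for some $i$. With $\sigma=\sum_i\Pr[v_{it}\in A_i]$, independence gives
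$$B(A)\ge1-e^{-\sigma}\ge\sigma/(1+\sigma).\tag{1}$$

**Lemma 1** (Border, 2007; Alaei et al., 2012). *A profile $(x_i)$ is feasible if and only if $\sum_i\mathbf{E}_v[x_i(v)\mathbf{1}[v\in A_i]]\le B(A)$ for all $A$. The feasible set is the projection of an explicit polytope of polynomial size, and every feasible profile can be implemented exactly in polynomial time.*

**Rules and Promises.** A *rule* is a pair of functions $(x,u)$ on $V_{it}$ such that $0\le x\le1$ and
$$u(v)\ge u(v')+(v-v')x(v')\quad\text{for all }v,v'.$$
Then $u$ is non-decreasing and $1$-Lipschitz. Convex combinations of rules are rules, and $u$ may be shifted by a constant. The *posted price* $a$ is the rule $(\mathbf{1}[v>a],(v-a)^+)$.

Below, the *past* consists of the reports and the seller's coins before the current period.

**Lemma 2.** *Suppose that the seller maintains promises $M_{it}\ge0$. In period $t$, based on the past, she chooses rules $(x_{it},u_{it})$ with feasible allocations and functions $\pi_{it}\ge0$ such that, for all $v$,*
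$$\pi_{it}(v)+\mathbf{E}[M_{it}\mid\text{past},\,v_{it}=v]=M_{i,t-1}+u_{it}(v)-\mathbf{E}_v[u_{it}].\tag{2}$$
*She implements $(x_{it})_i$, charges a buyer who reports $v$ the amount $v\cdot\mathbf{1}[i\text{ wins}]-\pi_{it}(v)$, and pays out $M_{iT}$ at the end. This mechanism is DBIC, even conditional on the past. A truthful buyer has non-negative utility in every period and expected total utility $M_{i0}$.*

A *schedule* specifies rules $(x_{it},u_{it})$ with feasible allocations for every $h_{t-1}$, and numbers $N_{it}(h_t)\ge0$ for $0\le t\le T$, such that
$$\mathbf{E}[N_{it}\mid h_{t-1},\,v_{it}=v]\le N_{i,t-1}+u_{it}(v)-\mathbf{E}_v[u_{it}].\tag{3}$$
Its *value* is $\mathbf{E}[\sum_{i,t}v_{it}x_{it}(v_{it})]-\sum_iN_{i0}$.

**Lemma 3.** *There is a schedule of value $\mathrm{OPT}$.*

## 3 Reserve Prices and Ex-Ante Caps

From now on $1/\epsilon\ge10$ is an integer and $K=\epsilon^{-1-1/\epsilon}$. Let $R_t=\max_{a\ge0}a\Pr[\max_iv_{it}\ge a]$ and $R=\sum_tR_t$. Selling each item at a fixed price to a random willing buyer shows that $R\le\mathrm{OPT}$. We assume $R>0$, as otherwise all values are zero.

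For $\kappa>0$, define
$$\theta_t(\kappa)=\min\Big\{a\ge0:\sum_i\Pr[v_{it}>a]\le\kappa\Big\}.$$
If $\theta_t(\kappa)>0$, then $\sum_i\Pr[v_{it}\ge\theta_t(\kappa)]>\kappa$. By (1), we therefore have $\theta_t(\kappa)\le(1+1/\kappa)R_t$.

The numbers $\theta_t(\epsilon^{-j})$ for $j=1,\dots,1+1/\epsilon$ are non-increasing and lie in $[0,2R_t]$. So for each $t$ we can choose $j\ge2$ such that
$$\theta_t:=\theta_t(\epsilon^{-j})\quad\text{and}\quad\theta'_t:=\theta_t(\epsilon^{1-j})\quad\text{satisfy}\quad0\le\theta'_t-\theta_t\le2\epsilon R_t.$$
We use $\theta_t$ as a reserve price and $H_t=\theta_t(\epsilon)\ge\theta_t$ as a high price.

Let $\delta_t=1/\sum_i\Pr[v_{it}\ge\theta_t]$ if $\theta_t>0$, and $\delta_t=0$ otherwise. Then $\delta_t\le\epsilon^j$. The ex-ante caps are
$$q_{it}=\Pr[v_{it}>\theta_t]+\delta_t\Pr[v_{it}\ge\theta_t],\qquad\text{so that}\quad\sum_iq_{it}\le K+1.$$
Finally, let
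$$z_t(v)=(v-\theta_t)^+,\qquad\mu_{it}=\mathbf{E}[z_t(v_{it})],\qquad C_{it}=\sum_{\tau>t}\mu_{i\tau}.$$
A rule for buyer $i$ in period $t$ is *capped* if $0\le u\le z_t$ and $\mathbf{E}_v[x]\le q_{it}$.

**Lemma 4.** *There is a schedule of value at least $(1-4\epsilon)\mathrm{OPT}$ in which every rule is capped and has $u_{it}(\min V_{it})=0$.*

We resolve contention by multiplying all allocations and utilities by one constant. This preserves (2).

**Lemma 5.** *Fix a period $t$.*

*(a) If $0\le x_i\le1$ and $\mathbf{E}_v[x_i]\le q_{it}$ for all $i$, then $x/(K+2)$ is feasible.*

*(b) If $x$ is feasible and $0\le\tilde x_i(v)\le\max\{x_i(v),\mathbf{1}[v>H_t]\}$ for all $i,v$, then $(1-\epsilon)\tilde x$ is feasible.*

Let $r_{it}$ be the maximum of $\mathbf{E}_v[vx-u]$ over capped rules, which is computable by a linear program. Let $g_{it}=\mathbf{E}[\min\{z_t(v_{it}),H_t-\theta_t\}]$. The *stakes* are
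$$w_{it}=r_{it}+\mathbf{E}[\min\{z_t(v_{it}),C_{it}\}]+g_{it}+\frac{R}{nT},\qquad s_i=\sum_{t=1}^Tw_{it},\qquad S=\sum_is_i.$$

**Lemma 6.** $S\le(10K/\epsilon)\,\mathrm{OPT}$.

We measure errors in buyer $i$'s promise after period $t$ on the scale $D_{it}=s_i+C_{it}>0$. We also fix the parameters
$$\eta=\frac{\epsilon^2}{210K},\qquad\Lambda=\frac{68}{\eta^4},\qquad\zeta=\frac{\eta}{20\Lambda T}.$$

## 4 From Plans to Mechanisms

### 4.1 Plans and Their Defects

Let $Q_t$ be the polytope of tuples $(x_i,u_i,c_i,b_i,y_i)_{i\le n}$ in which each $(x_i,u_i)$ is a capped rule, $(x_i)$ is feasible, $c_i$ is a function on $V_{it}$, $b_i$ and $y_i$ are numbers, and
$$0\le c_i\le u_i,\qquad b_i\ge0,\qquad b_i+c_i\le C_{it},\qquad\mathbf{E}_v[u_i-c_i]\le y_i\le\mu_{it}.$$
Intuitively, $y_i$ is the expected utility delivered now, $c_i(v)$ is the part of the rent that is deferred, and $b_i+c_i(v)$ is the intended promise. These constraints imply
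$$\mathbf{E}_v[vx_i]-y_i\le w_{it}-g_{it}\qquad\text{and}\qquad\mathbf{E}_v[c_i^2]\le D_{it}w_{it}.\tag{4}$$

A *plan* assigns a point of $Q_t$ to every $t$ and $h_{t-1}$, with no constraints between different histories. Its value is $\mathrm{Val}=\mathbf{E}[\sum_{i,t}(v_{it}x_{it}(v_{it})-y_{it})]$. The future utility that it delivers is
$$Y_{it}(h_t)=\mathbf{E}\Big[\sum_{\tau>t}y_{i\tau}\,\Big|\,h_t\Big]\in[0,C_{it}].$$
Its *defect* is the gap between this and the intended promise:
$$d_{it}(h_{t-1},v)=\mathbf{E}[Y_{it}\mid h_{t-1},\,v_{it}=v]-b_{it}-c_{it}(v)\in[-C_{it},C_{it}].$$

**Lemma 7.** *There is a plan $p^*$ with all defects zero and $\mathrm{Val}(p^*)\ge(1-4\epsilon)\mathrm{OPT}$.*

Split the defect into its mean $m_{it}=\mathbf{E}_v[d_{it}]$ and the remainder $e_{it}=d_{it}-m_{it}$. Let $k_{it}=\mu_{it}/D_{i,t-1}$. To account for the final payout, put $k_{i,T+1}=0$ and $w_{i,T+1}=s_i$. Define
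$$\rho_i(\tau,t)=\prod_{\tau<t'\le t}(1-\eta k_{it'}),\qquad\omega_{i\tau}=\sum_{t=\tau+1}^{T+1}w_{it}\,\rho_i(\tau,t)\le2s_i.$$
The *penalty* of a plan is
$$\Psi=\sum_i\sum_{t=1}^T\frac{w_{it}\mathbf{E}[m_{it}^2]+\omega_{it}\mathbf{E}[e_{it}^2]}{D_{it}^2}.$$
Defects are linear in the plan, so $\Psi$ is a positive semidefinite quadratic form. The discount $\rho_i$ keeps it bounded even when $D_{it}$ ranges over many orders of magnitude.

**Lemma 8.** *Every plan has $\Psi\le11S/\eta$.*

### 4.2 The Opt-Out Mechanism

The mechanism takes a plan and a *forecast*, which is any family of numbers $f_{it}(h_{t-1},v)\in[0,C_{it}]$. The forecast is *accurate* if, for all arguments,
$$\big|f_{it}(h_{t-1},v)-\mathbf{E}[Y_{it}\mid h_{t-1},\,v_{it}=v]\big|\le\zeta D_{it}.$$
We describe the mechanism for one buyer and drop the index $i$. Our estimates of $Y$ are $Z_{t-1}(h_{t-1})=y_t+\mathbf{E}_v[f_t]\in[0,C_{t-1}]$ and $Z_T=0$. We use the convention $0/0=0$.

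An *offer* is a pair $(x,\pi)$ as in Lemma 2. The *idle offer* is the high price together with a subsidy:
$$x^\circ(v)=\mathbf{1}[v>H_t],\qquad\pi^\circ(v)=(v-H_t)^++g_t.$$
It is a rule, delivers expected utility exactly $\mu_t$, and has revenue at least $-g_t$.

The buyer's account consists of *slices*, whose weights sum to $1$. A slice with coefficients $(\alpha,\beta)$ is owed $\alpha Z_t+\beta D_t$ after period $t$, and $M_t$ is the weighted average of these amounts. There are two kinds of slices:

- An *active* slice has $\alpha=1-8\eta$ and $\beta\in[3\eta,5\eta]$. A new slice is active with $\beta=4\eta$.
- A slice that has *opted out* has $\alpha=0$ and $\beta\in[\eta,1-\eta]$.

Initially there is one new slice. Period $t$ proceeds as follows, where $(x,u,c,b,y)$ is the plan's entry at $h_{t-1}$.

1. **Test.** If $|\mathbf{E}_v[f_t-c]-b|\le\eta D_t$, set $\hat c=c$ and $(\hat x,\hat\pi)=(x,\;u-c+y-\mathbf{E}_v[u-c])$. Otherwise the test fails, and we set $\hat c=0$ and $(\hat x,\hat\pi)=(y/\mu_t)(x^\circ,\pi^\circ)$. In both cases let $\hat b=\mathbf{E}_v[f_t-\hat c]$.

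2. **Renew.** Multiply all weights by $1-\eta k_t$ and add a new slice of weight $\eta k_t$. Let $\bar\alpha,\bar\beta$ be the resulting average coefficients, and let $\gamma=(M_{t-1}-\bar\alpha Z_{t-1}-\bar\beta D_{t-1})/\mu_t$.

3. **Offer.** Make the offer $\bar\alpha(\hat x,\hat\pi)+(\bar\beta+\gamma)(x^\circ,\pi^\circ)$ and receive the report $v$.

4. **Update.** Let $L=\lceil\zeta^{-3}\rceil$. Take the other buyers' actual profile of current reports and $L-1$ fresh samples of that profile. Let $\bar Z$ be the average of $Z_t(h_{t-1},v,\cdot)$ over these $L$ profiles, and put $\hat e_t=\bar Z-\hat b-\hat c(v)$. For each active slice:
   - If $\beta-\alpha\hat e_t/D_t\in[3\eta,5\eta]$, this becomes its new $\beta$.
   - Otherwise the slice opts out, with new coefficients $\big(0,\;\beta+\alpha(\hat b+\hat c(v))/D_t\big)$.

The offers to all buyers, and the final payouts $M_T$, are multiplied by $1-\epsilon$ and implemented as in Lemma 2.

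**Theorem 2.** *For every plan and forecast, the opt-out mechanism is DBIC, gives truthful buyers non-negative utility in every period, and has revenue at least $-\sum_iD_{i0}$. If the forecast is accurate, its revenue is at least*
$$(1-\epsilon)\,(\mathrm{Val}-\Lambda\Psi-18\eta S).$$

*Proof.* **Feasibility.** Whether or not the test fails, $-\eta D_t\le\hat b+\hat c\le(1+\eta)D_t$. A slice that opts out therefore gets a coefficient $\beta$ between $2\eta$ and $5\eta+(1-8\eta)(1+\eta)\le1-2\eta$. Hence every slice always has $\beta\ge\eta$ and $\alpha+\beta\le1-\eta$, and is owed an amount in $[0,D_t]$.

Renewal thus changes the average amount owed by at most $\eta k_tD_{t-1}=\eta\mu_t$. So $|\gamma|\le\eta$, and
$$0\le\bar\beta+\gamma\le1-\bar\alpha.$$
It follows that the offer has $\pi\ge0$ and an allocation of at most $\max\{x,x^\circ\}$. By Lemma 5(b), the scaled offers are feasible.

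**Incentives.** In both branches of the update, the new coefficients $(\alpha',\beta')$ of a slice satisfy
$$\alpha'\bar Z+\beta'D_t=\alpha(\hat b+\hat c(v))+\beta D_t.$$
This also holds for slices that opted out earlier.

Condition on the past and on the report $v$, with the other buyers truthful. The $L$ profiles are then i.i.d., and the new coefficients depend only on their multiset. Given this multiset, the expectation of $Z_t$ at the actual profile is $\bar Z$. Therefore
$$\mathbf{E}[M_t\mid\text{past},v]=\bar\alpha(\hat b+\hat c(v))+\bar\beta D_t$$
holds exactly.

Up to a constant, the left side of (2) is thus $\bar\alpha(\hat\pi+\hat c)+(\bar\beta+\gamma)\pi^\circ$. This forms a rule with the offered allocation, since $(\hat x,\hat\pi+\hat c)$ and $(x^\circ,\pi^\circ)$ are rules. The mean of the left side is
$$\bar\alpha(y+\mathbf{E}_v[f_t])+(\bar\beta+\gamma)\mu_t+\bar\beta D_t=\bar\alpha Z_{t-1}+\bar\beta D_{t-1}+\gamma\mu_t=M_{t-1}.$$
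So (2) holds and Lemma 2 applies. Revenue is welfare minus utility, and is therefore at least $-\sum_iD_{i0}$.

**Revenue.** Suppose the forecast is accurate. We consider one buyer, before the scaling by $1-\epsilon$. Write $\bar\alpha_t$ for $\bar\alpha$ in period $t$, and $\bar\alpha_{T+1}$ for the final average of $\alpha$.

Let $W_t=\mathbf{E}_v[vx]-y$ be the plan's value in period $t$, so that $W_t\le w_t-g_t$ by (4). If the test succeeds, the period's revenue is at least
$$\bar\alpha_tW_t-(1-\bar\alpha_t)g_t\ge W_t-(1-\bar\alpha_t)w_t.$$
If it fails, the revenue is at least $-g_t\ge W_t-w_t$. The final payout is at most $(1-\bar\alpha_{T+1})w_{T+1}$.

Let $\varphi_t$ be the probability that the test fails in period $t$. Let $O_t$ be the weight, after renewal in period $t$, of the slices that have opted out, with $O_{T+1}$ the final such weight. Since $1-\bar\alpha_t\le8\eta+O_t$, the expected loss relative to the plan is at most
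$$\sum_{t\le T+1}w_t\big(8\eta+\mathbf{E}[O_t]\big)+\sum_{t\le T}w_t\varphi_t.\tag{5}$$

To bound $O_t$, define
$$e'_t=e_t+\big(c(v)-\mathbf{E}_v[c]\big)\cdot\mathbf{1}[\text{the test fails}].$$
The test depends only on $h_{t-1}$, so the $e'_t$ are martingale differences. Moreover,
$$\hat e_t-e'_t=\big(\bar Z-\mathbf{E}[Y_t\mid h_{t-1},v]\big)-\big(\mathbf{E}_v[f_t]-\mathbf{E}[Y_t\mid h_{t-1}]\big).$$
Accuracy bounds both $|Z_t-Y_t|$ and the absolute value of the second bracket by $\zeta D_t$. By Chebyshev's inequality, $\bar Z$ is within $\zeta D_t$ of its conditional mean except with probability $\zeta$. So, except with probability $T\zeta\le\eta$, we have $|\hat e_t-e'_t|\le3\zeta D_t$ for all $t$.

Count the initial slice as created in period $1$. A slice created in period $a$ opts out before period $t$ only if $|\sum_{\tau=a}^{t'}\hat e_\tau/D_\tau|>\eta$ for some $t'<t$. Since $3T\zeta\le\eta/2$, outside the exceptional event this requires $|\sum_{\tau=a}^{t'}e'_\tau/D_\tau|>\eta/2$. By the maximal inequality for martingales, the latter has probability at most $4\eta^{-2}\sum_{\tau=a}^{t-1}\mathbf{E}[e_\tau'^2]/D_\tau^2$.

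The weights of the slices are deterministic. In period $t$, those created in periods up to $\tau$ have total weight $\rho(\tau,t)$. Hence
$$\mathbf{E}[O_t]\le\eta+\frac4{\eta^2}\sum_{\tau<t}\rho(\tau,t)\frac{\mathbf{E}[e_\tau'^2]}{D_\tau^2}.$$
By (4), $\mathbf{E}[e_\tau'^2]\le2\mathbf{E}[e_\tau^2]+2\varphi_\tau D_\tau w_\tau$. Using $\omega_\tau\le2D_\tau$, we find that (5) is at most
$$18\eta s+\frac8{\eta^2}\sum_t\frac{\omega_t\mathbf{E}[e_t^2]}{D_t^2}+\Big(\frac{16}{\eta^2}+1\Big)\sum_tw_t\varphi_t.$$
The tested quantity $\mathbf{E}_v[f_t-c]-b$ is within $\zeta D_t$ of $m_t$. A failure thus implies $|m_t|>\eta D_t/2$, so $\varphi_t\le4\mathbf{E}[m_t^2]/(\eta D_t)^2$. Summing over buyers, the loss is at most $18\eta S+68\eta^{-4}\Psi$. ∎

## 5 A PTAS for Multiple Buyers

It remains to maximize the concave function $G=\mathrm{Val}-\Lambda\Psi$ over plans. We represent a plan by a deterministic procedure that returns its entry at any given history.

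**Computing Forecasts.** Given a plan, draw and store independent samples of the entire value sequence. To compute $f_{it}(h_{t-1},v)$, overwrite the first $t-1$ periods of each sample by $h_{t-1}$ and its coordinate $(i,t)$ by $v$. Then average $\sum_{\tau>t}y_{i\tau}$ over the samples.

Each term lies in $[0,C_{it}]$ and has the correct mean, and there are at most $2^{\mathrm{poly}(|I|)}$ possible arguments. By Hoeffding's inequality and a union bound, $\mathrm{poly}(|I|,1/\zeta,\log(1/\chi))$ samples make the forecast accurate at all arguments with probability $1-\chi$.

**Theorem 3.** *Given $\chi\ge2^{-\mathrm{poly}(|I|)}$, we can construct a plan $p$ and a forecast such that, with probability at least $1-\chi$, the forecast is accurate and $G(p)\ge G(p^*)-3\eta S$. The construction, and each evaluation of the plan or forecast, takes time $|I|^{\mathrm{poly}(1/\eta)}$.*

*Proof.* For a plan $p$, let
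$$\Gamma_{it}(h_{t-1},v)=2(w_{it}m_{it}+\omega_{it}e_{it})/D_{it}^2.$$
For another plan $p'$ with defects $d'$, define the linear functional
$$\Phi(p')=\mathrm{Val}(p')-\Lambda\sum_{i,t}\mathbf{E}[\Gamma_{it}d'_{it}].$$
Expanding the quadratic form gives
$$G(p+\xi(p'-p))=G(p)+\xi\big(\Phi(p')-\Phi(p)\big)-\xi^2\Lambda\Psi(p'-p).\tag{6}$$
By Lemma 8, $0\le\Psi(p'-p)\le2\Psi(p')+2\Psi(p)\le44S/\eta$. Taking $\xi=1$ and $p'=p^*$ in (6) shows that $\Phi(p^*)-\Phi(p)\ge G(p^*)-G(p)$.

*One step.* Draw a fresh forecast $f$ for $p$. Define $\hat\Gamma$ and $\hat\Phi$ as above, using $f-b-c$ in place of the defects of $p$. If the forecast is accurate, then $|\hat\Gamma_{it}-\Gamma_{it}|\le10s_i\zeta/D_{it}$. Since $|d'_{it}|\le D_{it}$, every plan $p'$ satisfies
$$|\hat\Phi(p')-\Phi(p')|\le10\Lambda TS\zeta=\eta S/2.$$

By the tower property, $\hat\Phi(p')$ is the sum over $t$ of the expectation over $h_{t-1}$ of
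$$\sum_i\Big(\mathbf{E}_v\big[vx'_{it}+\Lambda\hat\Gamma_{it}\cdot(b'_{it}+c'_{it})\big]-\Big(1+\Lambda\sum_{\tau<t}\hat\Gamma_{i\tau}(h_{\tau-1},v_{i\tau})\Big)y'_{it}\Big).$$
This is a linear function of the entry of $p'$ at $h_{t-1}$, with coefficients determined by $h_{t-1}$. So $\hat\Phi$ is maximized by solving a separate linear program over $Q_t$ at each history. Let $p'$ return an optimal vertex, found by a fixed deterministic algorithm in the formulation of Lemma 1.

Replace $p$ by $p+\xi(p'-p)$, where $\xi=\eta^2/(44\Lambda)$. Write $\Delta=G(p^*)-G(p)$ for the gap before the step. Then $\Phi(p')-\Phi(p)\ge\Delta-\eta S$, so by (6) the new gap is at most
$$(1-\xi)\Delta+2\xi\eta S.$$

*Convergence.* Start from the plan whose entries are all zero. It has $G=0$, and $G(p^*)\le S$ by (4). After $J=\lceil\xi^{-1}\ln(1/\eta)\rceil$ steps the gap is at most $3\eta S$. Draw one more forecast for the final plan, and allow each of the $J+1$ forecasts failure probability $\chi/(J+1)$.

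*Running time.* Only the samples are stored. Evaluating an iterate at one history requires one linear program and polynomially many evaluations of the previous iterate. The recursion has depth $J=\mathrm{poly}(1/\eta)$. Every entry is a fixed convex combination of zero and at most $J$ vertices, whose bit lengths are polynomial regardless of the objective. Thus all numbers have polynomial length. ∎

*Proof of Theorem 1.* Run the opt-out mechanism on the output of Theorem 3, with $\chi=\epsilon R/\sum_iD_{i0}\le\epsilon$. By Theorem 2, the incentive and participation guarantees hold whatever samples are drawn.

By Lemma 6, $21\eta S\le\epsilon\,\mathrm{OPT}$. Together with Lemma 7, this shows that with probability at least $1-\chi$ the revenue is at least
$$(1-\epsilon)\big((1-4\epsilon)\mathrm{OPT}-21\eta S\big)\ge(1-6\epsilon)\mathrm{OPT}.$$
The remaining event contributes at least $-\chi\sum_iD_{i0}\ge-\epsilon\,\mathrm{OPT}$. So the expected revenue is at least $(1-8\epsilon)\mathrm{OPT}$.

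The mechanism keeps at most $T+1$ slices per buyer, evaluates the plan and forecast polynomially many times, and allocates using Lemma 1. Since $1/\eta=(1/\epsilon)^{O(1/\epsilon)}$, rescaling $\epsilon$ completes the proof. ∎

## 6 Discussions

### 6.1 Alternative Models

**Incentive Constraints.** Both our mechanism and our benchmark are Bayesian: a buyer knows the whole past but averages over the others' current and future values. Mirrokni et al. (2019) require truthfulness against every sequence of reports by the others. This can only lower the optimal revenue, so we earn a $1-\epsilon$ fraction of their benchmark too. Our mechanism need not satisfy their stronger constraint.

**Rebates.** As in Ashlagi et al. (2016) and Mirrokni et al. (2019), payments may be negative. We use this freedom when we deliver the utility $\pi$ to a buyer who loses, and in the final payout.

### 6.2 Open Questions

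1. Our exponent grows very quickly in $1/\epsilon$. Is there an FPTAS, or a scheme whose exponent does not depend on $\epsilon$?
2. Is there a PTAS for many buyers under the stronger incentive constraint above, or without rebates?
3. Can the result be extended to values that are correlated over time?

## A Missing Proofs for Promises, Reserves and Caps

*Proof of Lemma 2.* A truthful buyer's utility in period $t$ is $\pi_{it}(v_{it})\ge0$, and her final payout is non-negative. Averaging (2) over $v$ and using backward induction shows that her expected utility after period $t$, including the payout, is $M_{it}$. By (2), reporting $v'$ with value $v$ yields $(v-v')x_{it}(v')+u_{it}(v')$ plus a constant. This is maximized at $v'=v$. ∎

*Proof of Lemma 3.* Take an optimal mechanism. Let $N_{it}(h_t)\ge0$ be the conditional expectation of buyer $i$'s total utility over all $T$ periods. Let $x_{it}(v)$ and $u_{it}(v)$ be the expectations of $X_{it}$ and $N_{it}$ given $h_{t-1}$ and $v_{it}=v$. DBIC says that these form a rule. Since $\mathbf{E}_v[u_{it}]=N_{i,t-1}$, (3) holds with equality. The value is welfare minus utility, which is the revenue. ∎

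*Proof of Lemma 4.* We start from the schedule of Lemma 3, remove the allocations at or below the reserve, and then resell what was removed.

*Removing low allocations.* Consider a rule $(x,u)$ of the schedule, and let $v^+$ be the smallest support point above $\theta_t$. Put
$$x'(v)=x(v)\mathbf{1}[v>\theta_t],\qquad u'(v)=(u(v)-u(v^+))^+,$$
or $x'=u'=0$ if there is no such point. This is a rule. The only non-immediate case is $v\le\theta_t<v'$, where
$$u'(v')+(v-v')x(v')\le u'(v')+(v^+-v')x(v')\le u'(v^+)=0.$$
Also $0\le u'\le z_t$, and both $u'$ and $u-u'$ are non-decreasing.

Let $A=u(v)-\mathbf{E}_v[u]$ and $A'=u'(v)-\mathbf{E}_v[u']$. For a convex function $\psi$ with right derivative $\psi'$,
$$\mathbf{E}_v[\psi(A)-\psi(A')]\ge\mathbf{E}_v[\psi'(A')(A-A')]\ge0,$$
because both factors are non-decreasing in $v$ and the second has mean zero. By Strassen (1965), two distributions ordered in this way have a coupling with $\mathbf{E}[A\mid A']=A'$. Given $v$, draw $A$ from this coupling, and then draw $\tilde v$ from $F_{it}$ conditioned on $u(\tilde v)-\mathbf{E}_v[u]=A$. If $v\sim F_{it}$ then $\tilde v\sim F_{it}$, and
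$$\mathbf{E}[u(\tilde v)\mid v]-\mathbf{E}_v[u]=u'(v)-\mathbf{E}_v[u'].\tag{7}$$

Build a resampled history $\tilde h_t$ period by period. Each $\tilde v_{it}$ is drawn independently in this way, using the rule at $\tilde h_{t-1}$. Then $\tilde h_t$ has the same distribution as $h_t$. Use the rules $(x',u')$ at $\tilde h_{t-1}$ and the promises $N_{it}(\tilde h_t)$.

Given $h_{t-1}$, $\tilde h_{t-1}$ and $v_{it}$, the other buyers' resampled values follow their priors, independently of each other and of $\tilde v_{it}$. So (3) for the original schedule and (7) give (3) for the new rules, conditional on $\tilde h_{t-1}$. Averaging rules and promises over the resampling, given the real history, produces a schedule. We again write $(x',u')$ for its rules.

The initial promises are unchanged. Let $\ell=1-\sum_i\mathbf{E}_v[x'_{it}]$ be the probability that item $t$ is unsold at $h_{t-1}$. The welfare lost in period $t$ is at most $\theta_t\mathbf{E}[\ell]$.

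*Reselling.* Add to each buyer's rule the rule
$$x^+=\delta_t\big(\ell\,\mathbf{1}[v\ge\theta_t]+(1-\ell)\mathbf{1}[v>\theta'_t]\big),\qquad u^+=\delta_t\big(\ell z_t+(1-\ell)(v-\theta'_t)^+\big),$$
and add $\sum_{\tau>t}\delta_\tau\mu_{i\tau}$ to $N_{it}$. Since $0\le u^+\le\delta_tz_t$, (3) still holds.

If $\theta_t=0$, nothing was lost and nothing is added. Otherwise, we use $v\mathbf{1}[v>\theta'_t]-z_t\ge-(\theta'_t-\theta_t)\mathbf{1}[v\ge\theta_t]$ to see that period $t$ adds value
$$\sum_i\mathbf{E}_v[vx^+-\delta_tz_t]\ge\ell\theta_t-(\theta'_t-\theta_t).$$
The total value is therefore at least $\mathrm{OPT}-2\epsilon R\ge(1-2\epsilon)\mathrm{OPT}$.

*Feasibility.* Fix sets $A_i$, with $\sigma$ as in (1).

- If $\sigma\le1/\epsilon$, then $x'$ puts mass at most $B(A)$ on these sets, and $x^+$ puts at most $\epsilon^2\sigma\le(\epsilon+\epsilon^2)B(A)$.
- If $\sigma>1/\epsilon$, then $B(A)\ge1/(1+\epsilon)$, while the total mass of $x'+x^+$ is at most $(1-\ell)+\ell+\delta_t\epsilon^{1-j}\le1+\epsilon$.

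So dividing all rules and promises by $(1+\epsilon)^2$ restores feasibility, and leaves value at least $(1-4\epsilon)\mathrm{OPT}$. The resulting rules are capped, since $u'+u^+\le(1+\delta_t)z_t$ and $\mathbf{E}_v[x'+x^+]\le q_{it}$. Finally, subtract $u(\min V_{it})$ from each $u$. This preserves (3) and the caps. ∎

*Proof of Lemma 5.* (a) The mass $a=\sum_i\mathbf{E}_v[x_i\mathbf{1}[v\in A_i]]$ is at most $\min\{\sigma,K+1\}$. By (1), $B(A)\ge a/(1+a)\ge a/(K+2)$.

(b) Let $E_1$ be the event that some buyer has $v_{it}\in A_i$ and $v_{it}\le H_t$. Let $E_2$ be the event that some buyer has $v_{it}\in A_i$ and $v_{it}>H_t$, and let $\sigma_2\le\epsilon$ be the expected number of such buyers. The mass of $\tilde x$ on the sets $A_i$ is at most $\Pr[E_1]+\sigma_2$.

One buyer cannot witness both events, so independence and a union bound give $\Pr[E_1\cap E_2]\le\sigma_2\Pr[E_1]$. By (1), $\Pr[E_2]\ge(1-\epsilon)\sigma_2$. Hence $B(A)=\Pr[E_1\cup E_2]\ge(1-\epsilon)(\Pr[E_1]+\sigma_2)$. ∎

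*Proof of Lemma 6.* Suppose each buyer has her own mechanism, depending only on her reports, that satisfies (2) and respects the caps $q_{it}$ at every history. By Lemmas 2 and 5(a), these mechanisms can run together after scaling by $1/(K+2)$. Their revenues therefore sum to at most $(K+2)\mathrm{OPT}$. Using the rules that attain $r_{it}$, with $\pi=u$ and deterministic promises, gives $\sum_{i,t}r_{it}\le(K+2)\mathrm{OPT}$.

Next fix a buyer with $W:=\sum_t\mathbf{E}_v[\min\{z_t,C_t\}]>0$. We construct such a mechanism with revenue at least $W/30$. Let $t_0$ be the first period with $C_{t_0}<W/4$. The periods $t\ge t_0$ contribute at most $2C_{t_0}<W/2$ to $W$.

Let $\lambda=1/11$ and $\beta_0=5\lambda$. Call period $t$ *live* if $t<t_0$ and $|\beta_{t-1}-5\lambda|\le4\lambda$. In a live period set
$$c_t(v)=\lambda\min\{z_t(v),C_t\},\qquad\beta_t=\beta_{t-1}+\frac{c_t(v)-\mathbf{E}_v[c_t]}{C_t}.$$
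Otherwise set $c_t=0$ and $\beta_t=\beta_{t-1}$. Then $\beta_t\in[0,10\lambda]$ always.

The rule $(x_t,u_t)$ is $\beta_{t-1}$ times the posted price $\theta_t$, plus $\lambda$ times a second posted price. The second price is $\theta_t$ in a live period and $\theta_t+C_t$ otherwise. Since $x_t\le\mathbf{1}[v>\theta_t]$, the cap is respected. Put
$$\pi_t=u_t-c_t=\beta_{t-1}z_t+\lambda(z_t-C_t)^+,\qquad M_t=\beta_tC_t+\lambda\sum_{\tau>t}\mathbf{E}_v[(z_\tau-C_\tau)^+].$$
Then $\pi_t+M_t-u_t$ does not depend on the current report, and $\mathbf{E}_v[\pi_t+M_t]=M_{t-1}$. So (2) holds. Since $vx_t\ge u_t$, the revenue in period $t$ is at least $\mathbf{E}_v[c_t]$. The final payout is zero.

The martingale $\beta_t$ has final variance at most $\lambda^2\sum_{t<t_0}\mathbf{E}_v[\min\{z_t,C_t\}]/C_t\le4\lambda^2$. It stops once it leaves $[\lambda,9\lambda]$. By Chebyshev's inequality, all periods before $t_0$ are live with probability at least $3/4$. The revenue is therefore at least $\frac34\lambda\cdot\frac W2\ge W/30$.

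Finally, $\sum_ig_{it}\le KH_t\le K(1+1/\epsilon)R_t$. Altogether,
$$S\le\big(31(K+2)+K(1+1/\epsilon)+1\big)\mathrm{OPT}\le(10K/\epsilon)\,\mathrm{OPT}.\qquad∎$$

## B Missing Proofs for Plans

*Proof of Lemma 7.* Take the schedule of Lemma 4 and fix a buyer. Replace $N_t$ by $\min\{N_t,C_t\}$. This preserves (3), since $u-\mathbf{E}_v[u]\ge-\mu_t=C_t-C_{t-1}$, and it does not decrease the value.

We keep the rules and inductively construct $M_t\in[N_t,C_t]$, starting from $M_0=N_0$. Let $a=M_{t-1}-\mathbf{E}_v[u]$. By (3) at the lowest value, $a\ge0$. Set
$$b=\min\{a,C_t\},\qquad c(v)=\min\{a+u(v),C_t\}-b,\qquad y=M_{t-1}-b-\mathbf{E}_v[c].$$
Then $0\le c\le u$, $b+c\le C_t$, and $y=a-b+\mathbf{E}_v[u-c]\ge\mathbf{E}_v[u-c]$. If $a\le C_t$, then $y\le\mathbf{E}_v[u]\le\mu_t$. Otherwise $y=M_{t-1}-C_t\le\mu_t$. So the constraints of $Q_t$ hold.

By (3), $\mathbf{E}[N_t\mid h_{t-1},v]\le b+c(v)\le C_t$. Hence some convex combination $M_t$ of $N_t$ and $C_t$, with a coefficient depending on $(h_{t-1},v)$, satisfies $\mathbf{E}[M_t\mid h_{t-1},v]=b+c(v)$.

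Now $M_{t-1}=y+\mathbf{E}[M_t\mid h_{t-1}]$ and $M_T=0$, so $M_t=Y_t$ for all $t$. The defects therefore vanish. The plan's value equals the schedule's value, because $Y_0=N_0$. ∎

*Proof of Lemma 8.* Fix a buyer. Since $|m_t|\le D_t$, the terms involving $m$ contribute at most $s$. The terms involving $e$ sum to
$$\sum_{t\le T+1}w_t\sum_{\tau<t}\rho(\tau,t)\,\mathbf{E}[e_\tau^2]/D_\tau^2.$$
As $\sum_{t\le T+1}w_t=2s$, it suffices to bound each inner sum by $5/\eta$.

Let $\nu_\tau=Y_\tau/D_\tau\in[0,1]$. By the definition of $e_\tau$, Jensen's inequality and (4),
$$\mathbf{E}[e_\tau^2]/D_\tau^2\le2\,\mathbf{E}[\mathrm{Var}(\nu_\tau\mid h_{\tau-1})]+2w_\tau/D_\tau.$$
The last terms sum to at most $2$, since $D_\tau\ge s$.

For the variance, note that
$$\nu_{\tau-1}=y_\tau/D_{\tau-1}+(1-k_\tau)\mathbf{E}[\nu_\tau\mid h_{\tau-1}],\qquad0\le y_\tau/D_{\tau-1}\le k_\tau.$$
Thus $|\nu_{\tau-1}-\mathbf{E}[\nu_\tau\mid h_{\tau-1}]|\le k_\tau$, which gives
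$$\mathbf{E}[\mathrm{Var}(\nu_\tau\mid h_{\tau-1})]\le\mathbf{E}[\nu_\tau^2]-\mathbf{E}[\nu_{\tau-1}^2]+2k_\tau.$$

Write $\rho_\tau=\rho(\tau,t)\le1$, so that $\rho_\tau-\rho_{\tau-1}=\eta k_\tau\rho_\tau\ge0$. Both of the following sums telescope:
$$\sum_{\tau<t}\rho_\tau\big(\mathbf{E}[\nu_\tau^2]-\mathbf{E}[\nu_{\tau-1}^2]\big)\le\sum_{\tau<t}\big(\rho_\tau\mathbf{E}[\nu_\tau^2]-\rho_{\tau-1}\mathbf{E}[\nu_{\tau-1}^2]\big)\le1,\qquad\sum_{\tau<t}\rho_\tau k_\tau\le\frac1\eta.$$
The inner sum is therefore at most $2(1+2/\eta)+2\le5/\eta$. ∎
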